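# The p-parity conjecture for large primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a symplectic self-dual $p$-adic Galois representation of a number field, crystalline above $p$. We prove that the root number of $V$ gives the parity of its Bloch–Kato Selmer rank whenever $p$ is unramified in the field and large in terms of the degree, the dimension and the Hodge–Tate weights. No automorphy, ordinarity or irreducibility is assumed. Consequently, every abelian variety over every number field satisfies the $p$-parity conjecture for all but finitely many $p$, and finiteness of its Tate–Shafarevich group implies the parity conjecture for its rank. The theorem also covers all odd symmetric powers of modular forms of even weight and trivial character.

## 1. Introduction

### 1.1. Results

Let $p$ be an odd prime. Let $E/\mathbb Q_p$ be a finite extension with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$. The cyclotomic character $\chi$ has Hodge–Tate weight $+1$, and $\omega$ is its reduction. We call a Galois representation over $E$, $\mathcal O$ or $k$ *symplectic* if it carries a perfect alternating pairing with multiplier $\chi$. We write $h^i=\dim H^i$.

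Let $K$ be a number field with $r_2$ complex places. Let $V$ be a $2n$-dimensional symplectic representation of $G_K$ over $E$, unramified almost everywhere and de Rham above $p$. Let $t(V)$ be the sum of its positive Hodge–Tate weights, taken with multiplicity over all embeddings $K\to\overline E$. The root number of $V$ is
$$\varepsilon(V)=(-1)^{nr_2+t(V)}\prod_{v\nmid\infty}\varepsilon_v(V),$$
where $\varepsilon_v(V)=\pm1$ is the root number of the Weil–Deligne representation at $v$. The Bloch–Kato conjecture modulo 2, or *$p$-parity conjecture*, is the statement
$$\mathrm P(V):\qquad (-1)^{h^1_f(K,V)-h^0(K,V)}=\varepsilon(V).$$
Both sides are multiplicative in direct sums, and are unchanged by induction and by enlarging $E$.

**Theorem A.** *There is a function $C:\mathbb N\to\mathbb N$ with the following property. Let $K$ and $V$ be as above. Suppose that $p$ is unramified in $K$, that $V$ is crystalline above $p$ with weights in $[1-h,h]$, and that*
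$$p>\max\big(C([K:\mathbb Q]\dim V),\,4h\big).$$
*Then $\mathrm P(V)$ holds.*

We take $C\ge4$. Applying the theorem to Tate modules gives the following.

**Corollary B.** *Let $A$ be an abelian variety of dimension $g$ over a number field $K$, with root number $w(A/K)$. Let $p>C(2g[K:\mathbb Q])$ be unramified in $K$, and suppose $A$ has good reduction above $p$. Then*
$$(-1)^{\operatorname{corank}\operatorname{Sel}_{p^\infty}(A/K)}=w(A/K).$$
*If the $p$-primary part of the Tate–Shafarevich group of $A/K$ is finite for one such $p$, then $(-1)^{\operatorname{rank}A(K)}=w(A/K)$.*

For symmetric powers of modular forms the functional equation is known [NT], so we obtain the next statement.

**Corollary C.** *Let $f$ be a newform of even weight $\kappa$ and trivial character. Let $V_f$ be its $p$-adic representation, normalized to have determinant $\chi$. For each $m\geq1$ and all but finitely many $p$,*
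$$h^1_f\big(\mathbb Q,(\operatorname{Sym}^{2m-1}V_f)(1-m)\big)\equiv\operatorname{ord}_{s=1/2}L(s,\pi_f,\operatorname{Sym}^{2m-1})\pmod 2.$$
*For the symmetric cube this holds for every $p>\max(C(4),6\kappa-4)$ not dividing the level.*

By hard Lefschetz, Theorem A also applies, for all but finitely many $p$, to $H^{2r-1}(X_{\overline K},\mathbb Q_p(r))$ for every smooth projective $X/K$. We prove nothing about small primes or primes of bad reduction.

### 1.2. Previous results

The $p$-parity conjecture was known mainly in rank two. The known cases include:

- elliptic curves over $\mathbb Q$, by Monsky, Nekovář, Kim and T. and V. Dokchitser (see [DD1]), and over totally real fields [DD2, Ne1, Ne2, GM];
- residually irreducible elliptic newforms [Ne1];
- many Hilbert modular forms [JN, BKNO].

For elliptic curves over an arbitrary number field, [DD2] deduces the parity conjecture from finiteness of Tate–Shafarevich groups. The same implication is proved in [DM] for semistable principally polarized abelian surfaces, under conditions at 2. Certain abelian varieties with a suitable isogeny are treated in [CFKS].

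In general rank, the known theorems mostly compare two congruent representations. The most recent, due to Garai, Jha and Shekhar [GJS], assumes the Panchishkin condition and the vanishing of a $\mu$-invariant. It yields parity for symmetric cubes in certain Hida families.

The weaker assertion that sign $-1$ forces a nonzero Selmer group was studied through Eisenstein and CAP congruences by Skinner–Urban [SU] and Bellaïche–Chenevier [BC]. For the symmetric cube it is the goal motivating Mundy's paper [Mu1]. It is proved in [Mu2] under some hypotheses, conditionally on consequences of Arthur's conjectures for $\mathrm G_2$. For large $p$, Corollary C gives this nonvanishing and the full parity statement without using $\mathrm G_2$.

### 1.3. Method

The proof turns a nonvanishing theorem into a parity theorem.

1. The truth of $\mathrm P(V)$ depends only on the irreducible symplectic constituents of $\overline V$ (§§2, 3, 6). We may therefore replace $V$ by a representation with regular weights and open image. This is potentially automorphic, and Brauer induction reduces us to an automorphic representation over a totally real field.
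2. We perturb that representation $p$-adically so that the Selmer groups of $V$, $V(-1)$ and the adjoint representation all vanish (§4).
3. We show that this vanishing forces $\varepsilon(V)=+1$ (§5). If the sign were $-1$, a CAP representation would exist on a definite orthogonal group. Congruences would then produce an endoscopic representation violating Arthur's multiplicity formula.

Step 1 builds on Mazur–Rubin and Nekovář. Lowering Selmer ranks by level raising goes back to Bertolini–Darmon and W. Zhang [Zh]. We combine it with Ramakrishna's method [Ra], in the spirit of [FKP], using Sweeting's ultraprimes [Sw]. Step 3 uses Ribet's method in the form given in [BC], and the freeness over diamond operators familiar from Taylor–Wiles. Unlike the arguments of [SU, BC], it does not require the unit group of the base field to be finite. This is what allows us to use potential automorphy.

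We use Arthur's classification [Ar] and its extension to inner forms [Is]. The results on which [Ar] was conditional are supplied by the preprints [AGIKMS] and [HD].

## 2. Congruences

Let $L,L'$ be Lagrangians in a nondegenerate symmetric bilinear space, in characteristic not 2. Put $d(L,L')=\dim L/(L\cap L')\bmod 2$. The Lagrangians fall into two families, and $d(L,L')=0$ exactly when $L$ and $L'$ lie in the same family. Over a base where 2 is invertible, the two families form a finite étale double cover, so $d$ is locally constant. For a subspace $I\subset L'$,
$$d(L,L')=\dim I/(I\cap L)+d\big(((L\cap I^\perp)+I)/I,\ L'/I\big).\tag{2.1}$$

Let $T$ be a symplectic lattice over a nonarchimedean local field, de Rham if the residue characteristic is $p$. Let $H^1_f(T)$ be the preimage of $H^1_f(T[1/p])$. Its image $\mathcal F(T)\subset H^1(\overline T)$ is Lagrangian for the Tate pairing. For two symplectic lifts of the same $\overline T$, put
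$$\delta(T,T')=d(\mathcal F(T),\mathcal F(T')).$$
For crystalline lifts at a place above $p$, write
$$T\sim T'\quad\text{if}\quad\delta(T,T')\equiv t(T)-t(T')\pmod 2.$$
This is an equivalence relation.

Now let $F$ be totally real and let $\overline V$ be a symplectic representation of $G_F$ over $k$. Let $S$ be a finite set of finite places containing those above $p$ and those where $\overline V$ ramifies. Let $\mathbf T=(T_v)_{v\in S}$ be a collection of symplectic local lifts, crystalline above $p$. Let $\operatorname{Sel}_{\mathbf T}\subset H^1(G_{F,S},\overline V)$ be defined by the conditions $\mathcal F(T_v)$. Set
$$\mathfrak d(\mathbf T)=(-1)^{\dim\operatorname{Sel}_{\mathbf T}-h^0(F,\overline V)}\prod_{v\mid p}(-1)^{t(T_v)}\prod_{v\in S}\varepsilon_v(T_v).$$
This is unchanged if we enlarge $S$ using unramified lifts.

**Proposition 2.1** (Flach, Mazur–Rubin, Nekovář).

1. *If $\mathbf T$ comes from a global symplectic lattice $T$ unramified outside $S$, then $\mathfrak d(\mathbf T)=1$ if and only if $\mathrm P(T[1/p])$ holds.*
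2. *If $T_v\sim T'_v$ for all $v\mid p$, then $\mathfrak d(\mathbf T)=\mathfrak d(\mathbf T')$.*

*Proof.* Flach's alternating Cassels–Tate pairing gives
$$\dim\operatorname{Sel}_{\mathbf T}-h^0(F,\overline V)\equiv h^1_f(F,T[1/p])-h^0(F,T[1/p])\pmod 2;$$
see [Ne1, §1]. This proves (1).

By [MR, Theorem 1.4], $\dim\operatorname{Sel}_{\mathbf T}-\dim\operatorname{Sel}_{\mathbf T'}\equiv\sum_v\delta(T_v,T'_v)$. For $v\nmid p$, the main local theorem of [Ne2] says that $(-1)^{\delta(T_v,T'_v)}=\varepsilon_v(T_v)\varepsilon_v(T'_v)$. Crystalline symplectic representations have $\varepsilon_v=1$. This proves (2). ∎

A finite Galois module is *torsion crystalline*, with weights in a given interval, if it is a subquotient of a lattice in a crystalline representation with such weights. We use **Liu's theorem** [Li]: if all the $T/\varpi^m$ are torsion crystalline with weights in a fixed interval, then $T[1/p]$ is crystalline.

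**Lemma 2.2.** *Let $T_N$ and $T$ be symplectic crystalline lattices over a finite extension of $\mathbb Q_p$. Suppose that $T_N\to T$ as homomorphisms to $\mathrm{GSp}_{2n}(\mathcal O)$, and that $H^0(T)=0$.*

1. *After passing to a subsequence, the limits of cocycles with class in $H^1_f(T_N)$ span a Lagrangian $\mathcal L\subset H^1(T[1/p])$, and $\delta(T,T_N)=d(H^1_f(T[1/p]),\mathcal L)$.*
2. *If the $T_N$ have the same weights as $T$, then $T_N\sim T$ for all large $N$.*

*Proof.* The Galois group is topologically finitely generated. So the cocycles in (1) form saturated submodules of one fixed free module, of constant rank for large $N$. Pass to a subsequence that converges in the Grassmannian. The limit consists of cocycles for $T$ and contains the coboundaries. It is isotropic, because cup products are compatible with reduction modulo $\varpi^m$. By dimension it defines a Lagrangian $\mathcal L$.

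For large $N$, the space $\mathcal F(T_N)$ is the reduction of the preimage of $\mathcal L$ in $H^1(T)$. Both it and $\mathcal F(T)$ contain the image of the torsion of $H^1(T)$. Modulo that image, they are the reductions of two Lagrangian summands of the unimodular lattice $H^1(T)/\text{torsion}$. Hence $d$ can be computed over $E$, which proves (1).

In (2), Liu's theorem gives $\mathcal L=H^1_f(T[1/p])$ for every such subsequence. ∎

## 3. Changing the weights at $p$

Assume $p>4h$. Call a representation of $G_{\mathbb Q_p}$ *FL* if it is crystalline, or torsion crystalline, with weights in $[1-h,h]$. Fontaine–Laffaille theory [FL] describes these, compatibly with pairings, by filtered modules $M$ with an isomorphism $\operatorname{gr}M\to M$.

Every FL representation over $k$ has an FL lift, and the weights of the lift depend only on the reduction. By [BK, Lemma 4.5], the image of $H^1_f(T)$ in $H^1(\overline T)$ is the group of extensions of Fontaine–Laffaille modules, so it too depends only on $\overline T$. Thus *any two symplectic FL lifts are equivalent under $\sim$.*

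**Proposition 3.1.** *Let $\overline W$ be a symplectic FL representation over $k$. After enlarging $E$, it has symplectic crystalline lifts $W\sim W'$ such that $W$ is FL, and $W'$ is potentially diagonalizable with distinct weights outside $\{0,1\}$.*

We first treat induced representations. Let $L/\mathbb Q_p$ be unramified of even degree, with involution $c$ and fixed field $L_0$. Let $\psi$ be a crystalline character of $G_L$ such that $\operatorname{Ind}_L^{L_0}\psi$ has determinant $\chi$ and $\operatorname{Ind}_L^{\mathbb Q_p}\overline\psi$ is irreducible. Its weights satisfy $a_\sigma+a_{\sigma c}=1$.

Put $\Phi=\{\sigma:a_\sigma\ge1\}$. Choose positive multiples $b_\sigma$ of $p^{[L:\mathbb Q_p]}-1$, and define a character of $L^\times$, hence of $G_L$, by
$$\lambda(x)=\prod_{\sigma\in\Phi}\big(\sigma(x)/\sigma(cx)\big)^{b_\sigma}.$$
It is crystalline, congruent to 1 modulo $p$, and trivial on $L_0^\times$. So the representations $Z_s=\operatorname{Ind}_L^{\mathbb Q_p}(\psi\lambda^s)$ form a symplectic family over $\mathcal O\langle s\rangle$ with constant reduction.

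**Lemma 3.2.** $\delta(Z_0,Z_2)=0$.

*Proof.* The residual $H^0$ and $H^2$ vanish. Hence $\mathcal H=H^1(L,\mathcal O\langle s\rangle(\psi\lambda^s))$ is finite projective, commutes with base change, and has a perfect symmetric pairing. Its double cover of Lagrangian families is trivial modulo $\varpi$, hence trivial. This labels the two families in every fibre $\mathcal H_s$, compatibly with reduction.

Let $D_s$ be the $(\varphi,\Gamma)$-module of $\psi\lambda^s$ over the Robba ring of $L$, viewed as a family over $E\langle s\rangle$. With the elements $t_\sigma$ of [KPX, §6.2], we have
$$D_{s+1}\cong\prod_{\sigma\in\Phi}(t_\sigma/t_{\sigma c})^{b_\sigma}D_s.$$
Both $D_s$ and $D_{s+1}$ contain $D'_s=\prod_{\sigma\in\Phi}t_\sigma^{b_\sigma}D_s$. The two quotients are successive extensions of rank one torsion modules with Sen weights
$$a_\sigma+sb_\sigma+j\quad(0\le j<b_\sigma),\qquad 1-a_\sigma-sb_\sigma-j\quad(1\le j\le b_\sigma).$$
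At $s=0$ and $s=1$ these weights are nonzero, so the quotients have no cohomology.

By finiteness and base change for cohomology in families [KPX, §4.4], we obtain isomorphisms $u_s:\mathcal H_s\to\mathcal H_{s+1}$ over a Zariski open subset of $\operatorname{Spec}E\langle s\rangle$ containing $0$ and $1$. They are similitudes, because the two pairings agree on $D'_s$ up to a constant. The open set is connected. So $u_s$ either preserves the labels for all $s$ or exchanges them for all $s$.

Whether an extension is crystalline depends only on its $(\varphi,\Gamma)$-module with $t$ inverted. Hence $u_s$ carries $H^1_f(Z_s[1/p])$ to $H^1_f(Z_{s+1}[1/p])$ for $s=0,1$. Therefore $\delta(Z_0,Z_1)=\delta(Z_1,Z_2)$, and their sum is $0$. ∎

*Proof of Proposition 3.1.* Enlarge $k$ so that all constituents of $\overline W$ are induced from characters of unramified extensions and are absolutely irreducible. Let $\overline X$ be a maximal isotropic subrepresentation, with successive composition factors $\overline X_1,\dots,\overline X_r$, starting from the bottom. Then $\overline Z=\overline X^\perp/\overline X$ is an orthogonal sum of irreducible symplectic representations.

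*The lift $W$.* Lift each $\overline X_i$ to an FL representation $X_i$ induced from a crystalline character.

Consider a summand $\operatorname{Ind}_L^{\mathbb Q_p}\overline\psi$ of $\overline Z$. The alternating form pairs the $\overline\psi$-line with the $\overline\psi^c$-line, for an element $c$ of order exactly 2. Thus $\operatorname{Ind}_L^{L_0}\overline\psi$ has determinant $\omega$. Take a crystalline lift $\psi$ with weights in $[1-h,h]$. The character $\chi^{-1}\det\operatorname{Ind}_L^{L_0}\psi$ is residually trivial with weights of absolute value less than $2h$, so it is unramified. An unramified twist of $\psi$ makes it trivial. This gives a symplectic FL lift $Z$ of $\overline Z$ whose summands are as in Lemma 3.2.

Choose a symplectic splitting of the filtration on the Fontaine–Laffaille module of $\overline W$, compatible with our self-dual flag. The Frobenius is then a $k$-point of the parabolic subgroup $P\subset\mathrm{GSp}_{2n}$ stabilizing the flag. The lifts $X_i$ and $Z$ lift its Levi component. Lift its unipotent component arbitrarily. We obtain a symplectic FL lift $W$, with an isotropic sublattice $X$ lifting $\overline X$, and with graded pieces $X_i$, $Z$, $X_i^*(1)$.

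We may first twist the $X_i$ by generic unramified characters congruent to 1. So we may assume that, after inverting $p$, the groups $H^0$ and $H^2$ vanish on all these graded pieces, and $H^2$ vanishes on the graded pieces of the nilradical of $\operatorname{Lie}P$.

*The lift $W'$.* Multiply the character inducing $X_i$ by $x\mapsto\prod_\sigma\sigma(xp^{-v(x)})^{b_\sigma}$. Multiply each character inducing a summand of $Z$ by a character $\lambda^2$ as in Lemma 3.2. Take all exponents to be positive multiples of $p^N(p^{[L:\mathbb Q_p]}-1)$. This gives $X_{i,N}\to X_i$ and $Z_N\to Z$, and changes all weights by even integers.

Choose the exponents so that the weights of
$$X_{1,N},\dots,X_{r,N},\ Z_N,\ X_{r,N}^*(1),\dots,X_{1,N}^*(1)$$
are distinct, lie outside $\{0,1\}$, and drop by at least 2 from each term to the next.

By the vanishing of $H^2$, the map from $P$-valued lifts to Levi-valued lifts is smooth at $W$ on generic fibres. So for large $N$ there are $P$-valued lifts $W_N\to W$ with these graded pieces. A crystalline representation with all weights at least 2 has $H^1_f=H^1$, so $W_N$ is crystalline. It is potentially diagonalizable by [BLGGT, Lemma 1.4.3], since over an unramified extension it is a successive extension of characters.

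*The sign.* We now invert $p$. Let $\mathcal L$ be the limit Lagrangian of Lemma 2.2, and put $I=H^1(X)\subset H^1(W)$. Then $I^\perp/I=H^1(Z)$.

The space $H^1_f(W_N)$ is the preimage of $H^1_f(Z_N)$ in $H^1(X_N^\perp)$. The cocycles of $X_N$ converge to those of $X$, since the ranks agree. Hence $\mathcal L\supset I$, and $\mathcal L/I$ is the limit Lagrangian of the $Z_N$.

By exactness of $H^1_f$ on crystalline representations without invariants, $H^1_f(W)\cap I=H^1_f(X)$, and $H^1_f(W)$ induces $H^1_f(Z)$ in $I^\perp/I$. Let $b$ be the number of nonpositive weights of $X$. Then (2.1) and Lemmas 2.2 and 3.2 give, along a subsequence,
$$\delta(W,W_N)\equiv h^1(X)-h^1_f(X)+\delta(Z,Z_N)\equiv b.$$

A weight $a\le0$ of $X$ contributes $1-a$ to $t(W)$. The corresponding weight of $X_N$ is positive and congruent to $a$ modulo 2. All other contributions keep their parity. So $t(W)-t(W_N)\equiv b$, and we take $W'=W_N$. ∎

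## 4. Killing Selmer groups

In §§4 and 5, $F$ is totally real, $n\ge2$, and $p\ge2(2n+1)$. We consider finitely ramified representations $\rho:G_F\to\mathrm{GSp}_{2n}(\mathcal O)$ with multiplier $\chi$. We write $V$ for the underlying $E$-space and $\operatorname{ad}=\mathfrak{sp}(V)$. Call $\rho$ *good* if:

- **(a)** above $p$ it is crystalline and potentially diagonalizable, and for each embedding its weights are distinct and lie outside $\{0,1\}$;
- **(b)** $\overline\rho|_{G_{F(\zeta_p)}}$ is absolutely irreducible;
- **(c)** its image is open in the group of elements of $\mathrm{GSp}_{2n}(\mathcal O)$ with multiplier in $\mathbb Z_p^\times$;
- **(d)** it is automorphic.

Condition (d) means that there is a self-dual cuspidal representation $\pi$ of $\mathrm{GL}_{2n}(\mathbb A_F)$ such that $V$ corresponds locally to $\pi_v\otimes|\cdot|^{1/2}$. By [BLGGT, Theorem 2.1.1] and [Ca], this compatibility then holds at all finite places, each $\pi_v$ is tempered, and $V$ is pure of weight $-1$ everywhere. In particular $\varepsilon(V)=\varepsilon(\frac12,\pi)$. Purity also gives
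$$H^2(F_v,M)=0\quad\text{and}\quad H^1(F_v,M)=H^1_f(F_v,M)\tag{4.1}$$
for $v\nmid p$ and $M\in\{V,V(-1),\operatorname{ad}\}$.

**Proposition 4.1.** *Let $\rho$ be good. For every $m$ there is a good $\rho'\equiv\rho\pmod{\varpi^m}$, with the same weights, such that*
$$H^1_f(F,V')=H^1_f(F,V'(-1))=H^1_f(F,\operatorname{ad}')=0,$$
*and such that at some place $w_1\nmid p$ its parameter has an irreducible symplectic summand of multiplicity one.*

### 4.1. Ultraprimes

Let $S$ be a finite set of finite places containing those above $p$ and those where $\rho$ ramifies. Fix a nonprincipal ultrafilter on $\mathbb N$. In this section, limits and the phrase "most $N$" refer to it.

An *ultraprime* $\mathbf q$ is a sequence of distinct places $q_N\notin S$, with chosen arithmetic Frobenius elements and tame generators, such that $\rho(\operatorname{Frob}_{q_N})$ tends to an element $\gamma$. The multiplier $\nu$ of $\gamma$ is the limit of the norms of the $q_N$.

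Let $Q$ be a finite set of termwise distinct ultraprimes, and let $Q_N$ be the set of their $N$-th terms. For a finite module $M$, the groups $H^i(G_{F,S\cup Q_N},M)$ have bounded order. Let $H^i(Q,M)$ be their ultraproduct. For a lattice, take the inverse limit over its reductions; this is a finitely generated $\mathcal O$-module. For an $E$-space, invert $p$. Define local groups $H^i(\mathbf q,M)$ in the same way.

Ultraproducts and inverse limits of finite groups are exact. So long exact sequences, local duality and Poitou–Tate duality pass to these groups, as they do for ordinary $p$-adic cohomology (compare [Sw, §2]). For the modules built from $\rho$, evaluation on Frobenius and on the tame generator gives
$$H^1(\mathbf q,M)=M/(\gamma-1)M\ \oplus\ M^{\gamma=\nu}.$$
The first summand is the unramified subspace $L^{\rm ur}$.

We use three *types* $(j,e)$, namely $(2,+)$, $(1,+)$ and $(1,-)$. An element $\gamma$ has type $(j,e)$ if it is diagonal in a symplectic $\mathcal O$-basis, with eigenvalues
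$$e\nu^j,\ e\nu^{j-1},\dots,e\nu^{1-j},\qquad\alpha_i,\ \nu/\alpha_i\quad(j<i\le n),$$
where $\nu$ and the $\alpha_i$ are multiplicatively independent. We call the span of the first $2j$ eigenvectors the *block*. By (c), all three types occur in the image of $\rho$: the first two near the identity, and the third near a complex conjugation.

At an ultraprime of type $(j,e)$, define local conditions $L_{\mathbf q}(M)$ as follows.

- For $M=V$ at types $(2,+)$ and $(1,+)$, and for $M=V(-1)$ at type $(2,+)$, both summands of $H^1(\mathbf q,M)$ are lines. Take the *transverse* line $M^{\gamma=\nu}$.
- In the remaining cases with $M=V$ or $V(-1)$, we have $H^1(\mathbf q,M)=L^{\rm ur}$. Take the whole space.
- For $M=\operatorname{ad}$, take $\mathfrak t'\oplus\operatorname{ad}^{\gamma=\nu}$. Here $\mathfrak t'$ is the diagonal Cartan subalgebra of the $\mathfrak{sp}_{2n-2j}$ complementary to the block. The second summand is spanned by the $j$ simple root vectors of the block.

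In every case $\dim L_{\mathbf q}(M)=\dim L^{\rm ur}$. Let $\operatorname{Sel}_Q(M)$ be defined by these conditions and by $H^1_f$ at $S$. Let $\operatorname{Sel}^\perp_Q(M^*(1))$ be the dual Selmer group. Then
$$\dim\operatorname{Sel}_Q(M)=\dim\operatorname{Sel}^\perp_Q(M^*(1)).\tag{4.2}$$
This is the Greenberg–Wiles formula. For $M=V,V(-1),\operatorname{ad}$, the number of positive weights at each embedding is $n,n,n^2$ by (a). These are also the dimensions of the invariants of complex conjugation.

**Lemma 4.2.** *There is a nonempty $Q$ with $\operatorname{Sel}_Q(M)=0$ for $M=V,V(-1),\operatorname{ad}$.*

*Proof.* Pair $V(-1)$, $V$, $\operatorname{ad}$ with the types $(2,+)$, $(1,+)$, $(1,-)$ respectively. In each case $L_{\mathbf q}(M)\cap L^{\rm ur}$ has codimension one in $L^{\rm ur}$. We claim that if $\operatorname{Sel}_Q(M)\neq0$, then adding a suitable ultraprime of the paired type lowers its dimension.

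By (4.2), choose nonzero classes $x\in\operatorname{Sel}_Q(M)$ and $y\in\operatorname{Sel}_Q^\perp(M^*(1))$. It suffices to find $\mathbf q$ with
$$x_{\mathbf q}\notin L_{\mathbf q}(M),\qquad y_{\mathbf q}\notin L_{\mathbf q}(M)^\perp.\tag{4.3}$$
Indeed, global reciprocity against $y$ then forces every class of the new Selmer group to be unramified at $\mathbf q$. So the new group lies in the old one and omits $x$.

Fix $\gamma=\rho(g)$ of the required type. The conditions (4.3) say that two fixed nonzero linear forms $\ell,\ell'$, invariant under $\gamma$, do not vanish on the values of $x,y$ at Frobenius. Scale the classes and forms to be integral. Represent the classes modulo $\varpi^a$ by cocycles $x_N,y_N$.

Both $M$ and $M^*(1)$ are absolutely irreducible, and $H^1(\operatorname{im}\rho,-)$ vanishes on them. For $\operatorname{ad}$ this follows from Lazard's theorem and Whitehead's lemma. In the other cases a central element acts by a nontrivial scalar. Hence, modulo $\varpi^a$, restriction to $\ker\rho$ has kernel of exponent bounded independently of $a$.

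It follows that the $\mathcal O$-span of $x_N(\ker\rho)$ contains a fixed multiple of the lattice, for every $a$ and most $N$. The same holds for $y_N$. So for one large $a$ and most $N$, the maps $\ell x_N$ and $\ell'y_N$ are nonzero homomorphisms on $\ker\rho$.

A group is not the union of two cosets of index at least $p\geq3$. Hence some $g_N\in(\ker\rho)g$ satisfies $\ell x_N(g_N)\ne0$ and $\ell'y_N(g_N)\ne0$. By Chebotarev, choose a new place $q_N$ whose Frobenius agrees with $g_N$ under $x_N$, $y_N$ and $\rho\bmod\varpi^N$. This proves the claim.

Now kill the Selmer group of $V(-1)$, then that of $V$. Add one arbitrary ultraprime of type $(1,-)$, and finally kill the Selmer group of $\operatorname{ad}$. Each stage imposes the unramified condition on the modules already treated, so their Selmer groups stay zero. ∎

### 4.2. Proof of Proposition 4.1

Fix $Q$ as in Lemma 4.2. Put $D=\dim\mathfrak{sp}_{2n}$ and $b=|S|+|Q|$.

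*Local lifts.* For $v\in S$, consider the lifts of $\overline\rho|_{G_{F_v}}$ with multiplier $\chi$ near $\rho|_{G_{F_v}}$. If $v\mid p$, require them to be crystalline with the same weights. They form an $E$-analytic manifold whose tangent space is the space of cocycles with class in $H^1_f$. Its dimension is $D$ if $v\nmid p$, by (4.1). It is $D+n^2[F_v:\mathbb Q_p]$ if $v\mid p$ [BG].

At a place $q_N$ of type $(j,e)$ and norm $\nu_N$, use the tame lifts sending Frobenius and the tame generator to
$$g\operatorname{diag}\big(e\nu_N^j,\dots,e\nu_N^{1-j};\ t_i\alpha_i,\ \nu_N/(t_i\alpha_i)\big)g^{-1}\quad\text{and}\quad g\exp(Y)g^{-1}.\tag{4.4}$$
Here $g$ lies near 1 in a transversal to the diagonal torus of $\mathrm{Sp}_{2n}$, the $t_i$ lie near 1, and $Y\in\operatorname{ad}^{\gamma=\nu}$ lies near 0. There are $D$ parameters. These parametrizations converge to an immersion, whose tangent vectors at the origin have classes in $L_{\mathbf q}(\operatorname{ad})$.

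*Global equations.* Let $R_N$ be the deformation ring of $\overline\rho$ on $G_{F,S\cup Q_N}$ with multiplier $\chi$, with $\mathrm{Sp}_{2n}$-framings at $S\cup Q_N$. Let $R_N^{\rm loc}$ be the completed tensor product of the unrestricted local lifting rings. By (b), the standard relative presentation [BG, §4.1] is
$$R_N=R_N^{\rm loc}[[x_1,\dots,x_r]]/(f_{1,N},\dots,f_{r+n^2[F:\mathbb Q],N}).$$
The number $r$ is bounded, so we may take it constant. Normalize the $x_i$ to vanish at $\rho$.

Lift the $f_{i,N}$ to a power series ring, independent of $N$, in the $x_i$ and the matrix entries of local generators. This ring is compact, so the lifts have limits. Substitute the local parametrizations. We obtain analytic maps $\mathcal E_N$ from a fixed ball of dimension $bD+r+n^2[F:\mathbb Q]$ to $E^{r+n^2[F:\mathbb Q]}$. After shrinking the ball, they converge in the Gauss norm to a map $\mathcal E$. Since $\rho$ is a point of each $R_N$, we have $\mathcal E(0)=0$.

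An integral vector in $\ker d\mathcal E_0$ gives, for each $a$ and most $N$, a framed first-order deformation of $\rho\bmod\varpi^a$. In the limit it gives a class in $\operatorname{Sel}_Q(\operatorname{ad})=0$. So the kernel comes entirely from changes of framing, and has dimension at most $bD$. Therefore $d\mathcal E_0$ is surjective.

By Hensel's lemma, $\mathcal E_N$ has zeros $z_N\to0$ at which $d\mathcal E_N$ is surjective. They define lifts $\rho_N\to\rho$.

*The lifts are good.* Take $N$ in a suitable set of the ultrafilter. Condition (a) holds because, above $p$, $\rho_N$ lies on the same components of the crystalline lifting rings as $\rho$. Condition (b) is unchanged. The image of $\rho$ is open and has open Frattini subgroup, so $\rho_N$ has the same image. Condition (d) follows from automorphy lifting [BLGGT, Theorem 4.2.1 and Lemma 2.2.2].

In particular $V_N$ is pure. This forces the monodromy on each block in (4.4) to be regular nilpotent. The block is then a Steinberg parameter, twisted by a character of order at most 2. It is symplectic and has multiplicity one, so we may take $w_1\in Q_N$.

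*The Selmer groups vanish.* By (4.1) for $\rho_N$, the $D$ parameters in (4.4) account for all local first-order deformations at $q_N$. So $\ker d\mathcal E_N$ at $z_N$ is the space of all framed first-order deformations that are crystalline above $p$. It has dimension $bD$, and hence $H^1_f(F,\operatorname{ad}_N)=0$.

Finally let $M=V$ or $V(-1)$, and suppose $H^1_f(F,M_N)\ne0$ for most $N$. Choose primitive integral classes $x_N$. Their limit $x$ is nonzero modulo $\varpi$. It is nonzero in $H^1(Q,M)$, because the residual $H^0$ vanishes and so the integral $H^1$ is torsion-free. It satisfies the conditions at $S$, by Liu's theorem and (4.1).

Suppose the condition at $\mathbf q$ is transverse. Regularity of the monodromy gives $H^0(F_{q_N},M_N)=0$, so $H^1(F_{q_N},M_N)=0$ by (4.1). Thus $x_N(\operatorname{Frob}_{q_N})$ has zero component on the line where Frobenius acts by 1. The projections onto these lines converge, so $x_{\mathbf q}$ is transverse. Hence $0\neq x\in\operatorname{Sel}_Q(M)$, a contradiction. ∎

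## 5. Vanishing Selmer groups force root number $+1$

**Theorem 5.1.** *Let $\rho$ be good, and suppose*
$$H^1_f(F,V)=H^1_f(F,V(-1))=H^1_f(F,\operatorname{ad})=0.$$
*Suppose that at some $w_1\nmid p$ the parameter of $\pi$ has an irreducible symplectic summand of multiplicity one. Then $\varepsilon(V)=+1$.*

We assume $\varepsilon(\frac12,\pi)=-1$ and derive a contradiction. From (c) we use only that the image is Zariski dense in $\mathrm{GSp}_{2n}$, so we may enlarge $E$. The archimedean parameters show that $\pi$ is of symplectic type.

### 5.1. A CAP representation on a definite group

Let $G^*=\mathrm{SO}_{2n+3}$ be split, and let $H=\mathrm{SO}_{2n+1}\times\mathrm{SO}_3$ be its endoscopic group. We identify $\pi_v$ with its parameter. For a parameter $\tau$ of $\mathrm{SO}_3=\mathrm{PGL}_2$, let $s=(1,-1)$ in the centralizer of $\pi_v\oplus\tau$.

Let $G_v$ be an inner form of $G^*$ over $F_v$, with Kottwitz sign $e_v$. For a test function $f$ on $G_v$, write $f^{G^*}(\tau)$ and $f^H(\tau)$ for the stable characters of $\pi_v\oplus\tau$, evaluated on the transfers of $f$. For tempered $\tau$, the character identities of [Ar, Is] (due to Shelstad at real places) are
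$$f^{G^*}(\tau)=e_v\sum_\delta\operatorname{tr}\delta(f),\qquad f^H(\tau)=e_v\sum_\delta\langle s,\delta\rangle\operatorname{tr}\delta(f).\tag{5.1}$$
The sums run over the $L$-packet of $\pi_v\oplus\tau$ for $G_v$. At a finite place, the members of a tempered packet correspond to the characters of the component group whose value on the central element $-1$ is $+1$ for the split form and $-1$ for the nonsplit form.

Let $[2]$ be the Arthur parameter of the trivial representation of $\mathrm{PGL}_2$. Let $\mathrm{St}$ be the Steinberg parameter, or the weight two parameter if $v$ is real. Let $\tau_0=|\cdot|^{1/2}\oplus|\cdot|^{-1/2}$; for this parameter we use standard characters. For $*=G^*$ and $*=H$,
$$f^*([2])=f^*(\tau_0)-f^*(\mathrm{St}).\tag{5.2}$$

For $H$, this is the decomposition of a principal series of $\mathrm{PGL}_2$. For $G^*$, the stable characters are defined by twisted characters of $\mathrm{GL}_{2n+2}$ [Ar, §2.2]. The standard module $|\cdot|^{1/2}\times\pi_v\times|\cdot|^{-1/2}$ has two constituents: the generic representation $\pi_v\times\mathrm{St}$ and the Langlands quotient $\pi_v\times1_{\mathrm{GL}_2}$. Both are irreducible because they are unitarily induced. The Whittaker-normalized twisting operator on the standard module induces the Whittaker-normalized operator on the first. By definition it induces Arthur's operator on the second. This proves (5.2).

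Analytic continuation of (5.1) from $\tau=|\cdot|^{it}\oplus|\cdot|^{-it}$ gives
$$f^{G^*}(\tau_0)=f^H(\tau_0)=e_v\sum_\sigma\operatorname{tr}\big(|\cdot|^{1/2}\rtimes\sigma\big)(f).\tag{5.3}$$
Here $\sigma$ runs over the packet of $\pi_v$ for the orthogonal factor of the Levi subgroup of type $\mathrm{GL}_1\times\mathrm{SO}_{2n+1}$. The sum is empty if $G_v$ is compact at a real place. It is also empty if $v$ is finite, $G_v$ is nonsplit and $\pi_v$ is unramified.

We now choose the global group. For real $v$, let $G_v$ be compact. By (a), the parameter $\pi_v\oplus\mathrm{St}$ is discrete, so its packet consists of one finite-dimensional representation $\xi_v$. Put $\xi=\bigotimes_{v\mid\infty}\xi_v$. Choose a set $S^-$ of at most one finite place, prime to $p$ and unramified for $\pi$, such that
$$(-1)^{|S^-|}\prod_{v\mid\infty}\langle s,\xi_v\rangle=-1.\tag{5.4}$$

Let $G/F$ be the inner form that is compact at infinity, nonsplit at $S^-$, and split at all other finite places except possibly $w_1$. The product formula for Hasse invariants determines $G_{w_1}$. At $v\in S^-$ the centralizer of $\pi_v$ is connected, so $s$ and $-1$ have the same image in the component group. Hence
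$$\langle s,\delta\rangle=-1\quad\text{for }v\in S^-\text{ and every }\delta\text{ in (5.1)}.\tag{5.5}$$

Define $\Pi=\bigotimes\Pi_v$ as follows.

- At infinity, $\Pi_v=\xi_v$.
- At $S^-$, $\Pi_v$ is any member of the packet of $\pi_v\oplus\mathrm{St}$.
- Elsewhere, $\Pi_v$ is the nontempered Langlands quotient of one of the modules in (5.3), chosen spherical when $\pi_v$ is unramified.

The hypothesis at $w_1$ ensures that the sum (5.3) is nonempty there.

**Lemma 5.2.** *$\Pi$ is automorphic.*

*Proof.* Apply the stabilized trace formula for $G$ and Arthur's stable multiplicity formula [Ar, §3.3 and Theorem 4.1.2] to $\psi=\pi\boxplus[2]$. Only $G^*$ and $H$ contribute. The component group has order two, and Arthur's sign is $\epsilon_\psi(s_\psi)=\varepsilon(\frac12,\pi)$. So the trace of $\bigotimes f_v$ on the $\psi$-part of the spectrum is
$$\tfrac12\Big(\varepsilon(\tfrac12,\pi)\prod_vf_v^{G^*}([2])+\prod_vf_v^H([2])\Big).$$

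Use (5.1)–(5.3) to find the coefficient of $\Pi_v$ in the two local distributions. At infinity and at $S^-$ the coefficients are $-e_v$ and $-e_v\langle s,\Pi_v\rangle$. Elsewhere both are $e_v$. Since $\prod e_v=1$, equations (5.4) and (5.5) show that the multiplicity of $\Pi$ is $\pm\frac12(\varepsilon(\frac12,\pi)-1)\ne0$. ∎

### 5.2. A representation that cannot exist

Let $\Pi'$ be any automorphic representation of $G$ with $\Pi'_\infty=\xi$. The stabilization attaches to it a parameter $\psi'=\boxplus\,\pi_i[d_i]$. This is discrete because the infinitesimal character is regular algebraic (see [Is, Ta]). At split finite places, Arthur's character identities put $\Pi'_v$ in the packet of $\psi'_v$.

The Galois representations of the $\pi_i$ give a semisimple representation $\rho_{\Pi'}\cong\rho_{\Pi'}^*(1)$ of dimension $2n+2$. Its weights are those of $V$, together with $0$ and $1$. In particular $\rho_\Pi=V\oplus1\oplus\chi$. At a split place $v$, Mœglin's results on local packets [Mœ] and local-global compatibility give two facts.

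- If $\Pi'_v$ is spherical, then $\psi'_v$ is unramified. So $\rho_{\Pi'}$ is unramified at $v$ if $v\nmid p$, and crystalline if $v\mid p$.
- Suppose $v\nmid p$ and the normalized Jacquet module of $\Pi'_v$ along the Borel subgroup contains $(\theta_1,\dots,\theta_{n+1})$. Then the semisimplification of $\rho_{\Pi'}|_{W_{F_v}}$ is $\bigoplus_i(\theta_i\oplus\theta_i^{-1})|\cdot|^{1/2}$.

Choose a finite set $S\supset S^-$ of finite places containing those above $p$ and those where $\pi$ ramifies. Enlarging $S$ if necessary, choose a neat level $U=\prod U_v$ with $\Pi^U\ne0$, hyperspecial above $p$ and outside $S$.

Let $v\in S\smallsetminus S^-$ with $v\nmid p$. Consider the representations with $U_v$-fixed vectors in the packets of $\pi_v\oplus\tau$, for $\tau$ discrete. There are finitely many, by Harish-Chandra's finiteness theorem for discrete series of Levi subgroups. They are tempered, so none is $\Pi_v$. By the density theorem, there is an $\mathcal O$-valued Hecke operator $f_v$ of level $U_v$ that kills them all and acts on $\Pi_v^{U_v}$ by a nonzero scalar. Let $f$ be the product of these operators.

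**Lemma 5.3.** *There is no place $q\notin S$ and automorphic $\Pi'$, with $\Pi'_\infty=\xi$, such that:*

1. *$f$ is nonzero on the vectors of $\Pi'$ fixed by $U_v$ for all $v\ne q$;*
2. *$\rho_{\Pi'}=V\oplus W$, and inertia at $q$ acts on $W$ through $\theta\oplus\theta^{-1}$ with $\theta^2\ne1$.*

*Proof.* The representation $V$ is irreducible of dimension $2n\geq4$. So either $\psi'$ is a single cuspidal representation $\pi'$, or $\psi'=\pi\boxplus\psi_2$ with $\psi_2$ of dimension two.

*The cuspidal case.* We first show that the algebraic monodromy group of $V\oplus W$ has rank $n+2$. Otherwise its identity component would be isogenous to $\mathrm{GSp}_{2n}$. As $n\ge2$, the restriction of $W$ to an open subgroup would then be a sum of powers of $\chi$. By its weights it would be $1\oplus\chi$, contradicting the purity of the representation attached to $\pi'$.

By [PT, Theorem D], the compatible system of $\pi'$ has an absolutely irreducible member $\rho'_\ell$. Let $V_\ell$ be the corresponding member of the system of $\pi$. Let $\mathbf M$ be the monodromy group of $V_\ell\oplus\rho'_\ell\oplus\chi_\ell$, and let $\mathbf S$ be a maximal torus.

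The rank of a monodromy group is the dimension of the closure of the set of Frobenius characteristic polynomials. So it is independent of $\ell$. The weights of $\mathbf S$ on $\rho'_\ell$ therefore have the form $\mu_i,\ \chi_\ell-\mu_i$, with $\mu_1,\dots,\mu_{n+1},\chi_\ell$ linearly independent. They are distinct, and all are vertices of their convex hull. By irreducibility, the normalizer of $\mathbf S$ permutes them transitively.

But the characteristic polynomial on $V_\ell$ divides that on $\rho'_\ell$. This holds for Frobenius elements, and hence on all of $\mathbf M$. So the weights of $V_\ell$ form a nonempty proper subset stable under the normalizer, a contradiction.

*The endoscopic case.* By (2), $\psi_2$ is not $\eta[2]$ with $\eta^2=1$. So it is a cuspidal representation $\pi_2$ of $\mathrm{PGL}_2$. It has weight two at infinity and is therefore tempered. The multiplicity formula for generic parameters [Is] gives $\prod_v\langle s,\Pi'_v\rangle=1$.

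At finite $v\notin S^-$, the parameter $\pi_{2,v}$ is not discrete. This follows from (2) at $q$, from the choice of $f$ at the places of $S$ prime to $p$, and from unramifiedness elsewhere. So $s$ lies in the identity component of the centralizer, and $\langle s,\Pi'_v\rangle=1$. By (5.4) and (5.5), the product over all places is $-1$, a contradiction. ∎

We now construct a representation forbidden by Lemma 5.3.

### 5.3. Congruences at an auxiliary prime

Fix $g_0\in G_F$ with $\chi(g_0)=1$ such that $\rho(g_0)$ has distinct eigenvalues. None of them equals 1. For each $N$, choose a place $q=q_N\notin S$ with a geometric Frobenius $\phi$ satisfying $\rho(\phi)\equiv\rho(g_0)\pmod{p^N}$. Then $\mathrm Nq\equiv1\pmod{p^N}$. We suppress $N$ from the notation. *Bounded* means bounded independently of $N$, for large $N$.

The normalized Jacquet module of $\Pi_q$ has an eigencharacter with some coordinate, say the $i$-th, equal to $|\cdot|^{\pm1/2}$. Let $U_0$ be obtained from $U$ by taking Iwahori level at $q$. Let $U_1\subset U_0$ be the kernel of a surjection $U_0\to\Delta=\mathbb Z/p^N$ factoring through the $i$-th coordinate of the torus.

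The usual Hecke operators at $q$ are invertible over $\mathbb Z[1/\mathrm Nq]$. They identify the invariants at level $U_1$ with the corresponding part of the Jacquet module. So there is an integral operator $u$ whose eigenvalue on a character $\theta$ is $(\theta_i|\cdot|^{1/2})(\phi)$.

Let $\mathbb T$ be the abstract $\mathcal O$-algebra generated by $u$ and the spherical operators outside $S\cup\{q\}$. Our eigenvector in $\Pi$ defines a homomorphism $\lambda:\mathbb T\to\mathcal O$ with $\lambda(u)\equiv1\pmod{p^N}$.

Let $\Sigma$ be the finite set of pairs $x=(\Pi',\theta)$ such that:

- $\Pi'$ is automorphic, with $\Pi'_\infty=\xi$ and $f\,\Pi'^{U_1}\ne0$;
- $\theta$ occurs at level $U_1$ in $\Pi'_q$, and $\theta_i$ is ramified.

Each pair gives a homomorphism $\mathbb T\to\overline E$ and a Galois representation $\rho_x$. For a subset $\Sigma'\subset\Sigma$, let $A(\Sigma')$ be the image of $\mathbb T$ in $\prod_{x\in\Sigma'}\overline E$.

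Call a sequence of subsets $\Sigma'$, indexed by $N$, *close* if $\lambda\bmod\varpi^m$ factors through $A(\Sigma')$ for some $m=m_N\to\infty$. Close sets are nonempty for large $N$.

**Lemma 5.4.**

1. *$\Sigma$ is close.*
2. *Let $\Sigma'$ be close, and let $a\in A(\Sigma')$ be such that $\lambda(a)$ has bounded valuation. Then $\{x\in\Sigma':a(x)\neq0\}$ is close.*

*Proof.* (1) Let $\mathcal M$ be the $\mathcal O$-module of algebraic modular forms of weight $\xi$ and level $U_1$. By neatness it is free over $\mathcal O[\Delta]$, and $\mathcal M^\Delta$ is the module of level $U_0$. The norm map gives a Hecke-equivariant isomorphism
$$(\mathcal M/\mathcal M^\Delta)_\Delta\cong\mathcal M^\Delta/p^N.$$

Let $w$ be the order of the Weyl group, which bounds the dimension of the Jacquet modules. If $t\in\mathbb T$ vanishes on $\Sigma$, then $t^wf$ kills the torsion-free module $\mathcal M/\mathcal M^\Delta$. So it kills $\mathcal M^\Delta/p^N$. Apply this to a primitive $\lambda$-eigenvector on which $f$ acts by its fixed nonzero scalar $c_f$. We get $\lambda(t)^wc_f\equiv0\pmod{p^N}$, which proves (1).

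(2) If $t$ vanishes on the smaller set, then $at=0$ in $A(\Sigma')$. Hence $\lambda(a)\lambda(t)\equiv0\pmod{\varpi^m}$. ∎

From now on, "torsion crystalline" refers to a fixed interval containing the weights of $V$ and $V(-1)$.

**Lemma 5.5.** *Let $M$ be a stable lattice in $V$ or $V(-1)$. There is a constant $c$, independent of $m$ and of large $N$, such that $\varpi^c$ kills every class in $H^1(G_{F,S\cup\{q\}},M/\varpi^m)$ whose extension is torsion crystalline above $p$.*

*Proof.* These classes form a submodule. The ramification of a class at $q$ lies in $(M(-1)/\varpi^m)^{\phi=1}$. This group has bounded exponent, because $\chi(g_0)=1$ and $\rho(g_0)$ has no eigenvalue 1. The torsion of $H^2(G_{F,S},M)$ is finite. So a bounded multiple of any class lifts to the free module $H^1(G_{F,S},M)$.

Suppose there is no bound. Then there are primitive classes $y_j\in H^1(G_{F,S},M)$ and integers with $m_j-a_j\to\infty$ such that $\varpi^{a_j}y_j\bmod\varpi^{m_j}$ is torsion crystalline. The extension defined by $y_j\bmod\varpi^{m_j-a_j}$ is a subquotient of this one. A limit point of the $y_j$ is primitive, and it is crystalline by Liu's theorem. By (4.1) it is a nonzero class in $H^1_f(F,M[1/p])$, contrary to hypothesis. ∎

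### 5.4. Proof of Theorem 5.1

We shrink $\Sigma$ several times using Lemma 5.4(2), and write $A=A(\Sigma)$. Using an idempotent, we may assume $A$ is local. Let $I$ be the kernel of $\lambda:A\to\mathcal O/\varpi^m$. By Chebotarev, the traces of the $\rho_x$ form an $A$-valued pseudocharacter. Modulo $I$ it equals $\operatorname{tr}\rho+1+\chi$.

**Step 1: splitting off a deformation of $V$.** Let $B$ be the image of $A[G_F]$ in $\prod_x\operatorname{End}(\rho_x)$. The residual constituents $\overline\rho,1,\omega$ are distinct; number them $0,1,2$. By [BC, §§1.4–1.5], $B$ is a generalized matrix algebra with finite $A$-modules $A_{ij}$, and $A_{ij}A_{ji}\subset I$ for $i\ne j$.

For $\{i,j,l\}=\{0,1,2\}$, put $A'_{ij}=A_{ij}/A_{il}A_{lj}$. Let $J$ be $I$ or the maximal ideal. By [BC, Theorem 1.5.5], $\operatorname{Hom}_A(A'_{ij},A/J)$ injects into the group of $B/JB$-module extensions of the $j$-th constituent by the $i$-th. Finite $B$-modules are quotients of powers of $B$, so they are torsion crystalline above $p$.

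First take $J$ maximal. The residual groups $H^1(G_{F,S\cup\{q\}},-)$ have bounded dimension, so each $A'_{ij}$ has a bounded number of generators. By Nakayama's lemma, $A_{ij}$ is generated by lifts of these, together with products of the corresponding lifts for $A'_{il}$ and $A'_{lj}$. So $A_{ij}$ also has a bounded number of generators.

Next take $J=I$. Since $V^*\cong V(-1)$ and $V^*(1)\cong V$, Lemma 5.5 applies to the extensions of $\rho$ by $1$ and by $\chi$, after dualizing and twisting. It gives
$$\varpi^cA_{10}\subset A_{12}A_{20}+IA_{10},\qquad\varpi^cA_{20}\subset A_{21}A_{10}+IA_{20}.$$
As $A_{12}A_{21}\subset I$, it follows that
$$\varpi^{2c}(A_{10}\oplus A_{20})\subset I(A_{10}\oplus A_{20}).$$
The determinant trick gives an element $a\in A$ that kills $A_{10}\oplus A_{20}$ and is congruent modulo $I$ to a bounded power of $\varpi$.

Discard the points where $a$ vanishes. Now $A_{10}=A_{20}=0$, so the diagonal block of index 0 is a representation
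$$\rho_A:G_{F,S\cup\{q\}}\to\mathrm{GL}_{2n}(A)$$
lifting $\rho\bmod\varpi^m$. At each point, $\rho_x=V_x\oplus W_x$, where $V_x$ is the specialization of $\rho_A$. The residual constituents distinguish the two summands, so $V_x\cong V_x^*(1)$.

**Step 2: locating the ramification at $q$.** Let $P(X)=\prod_j(X-\alpha_j)$ be the characteristic polynomial of $\rho_A(\phi)$. Consider
$$a=P(u)\prod_{j\ne l}(\alpha_j-\mathrm Nq\cdot\alpha_l)\in A.$$
By the choice of $g_0$, the valuation of $\lambda(a)$ is bounded. Discard the zeros of $a$.

Since $P(u)\ne0$ at $x$, the character $\theta_i|\cdot|^{1/2}$ does not occur in $V_x$. By self-duality, neither does $\theta_i^{-1}|\cdot|^{1/2}$. These are the only ramified characters in $\rho_x$ at $q$. So both occur in $W_x$, and inertia acts unipotently on $V_x$. The second factor of $a$ excludes nonzero monodromy. Hence $\rho_A$ is unramified at $q$.

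**Step 3: rigidity.** Let $R$ be the quotient of the universal $\mathrm{GL}_{2n}$-deformation ring of $\overline\rho|_{G_{F,S}}$ classifying deformations $r\cong r^*(1)$ whose finite quotients are torsion crystalline above $p$. This Noetherian ring is independent of $N$.

Let $\mathfrak p$ be the prime of $R$ defined by $\rho$. By Liu's theorem and (4.1), the tangent space of $R[1/p]$ at $\mathfrak p$ lies in $H^1_f(F,\operatorname{ad})=0$. So $R_{\mathfrak p}$ is a field, and some $a\in R\smallsetminus\mathfrak p$ kills $\mathfrak p$.

The representation $\rho_A$ gives a map $R\to A$. The image of $a$ has $\lambda$-value $a(\rho)\bmod\varpi^m$, which has bounded valuation. Discard its zeros. At every remaining point, $V_x\cong V$.

The remaining set is close, so it is nonempty for large $N$. At any of its points, $\rho_x=V\oplus W_x$, and inertia at $q$ acts on $W_x$ by $\theta_i\oplus\theta_i^{-1}$. On inertia, $\theta_i$ has odd order greater than 1. This contradicts Lemma 5.3 and proves Theorem 5.1. ∎

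**Corollary 5.6.** *$\mathrm P(V)$ holds for every good $\rho$.*

*Proof.* Take $\rho'$ from Proposition 4.1 with $m$ large. Theorem 5.1 gives $\mathrm P(V')$. By (a), $V$ has no local invariants above $p$. So Lemma 2.2(2) and Proposition 2.1 give $\mathrm P(V)$. ∎

## 6. Proof of Theorem A

**Proposition 6.1.** *Let $n\ge1$ and $p\geq2(2n+1)$. Let $\rho:G_{\mathbb Q}\to\mathrm{GSp}_{2n}(\mathcal O)$ be finitely ramified with multiplier $\chi$, and satisfy (a), (b), (c). Then $\mathrm P(V)$ holds.*

*Proof.* If $n=1$, then $V$ is modular, by the known cases of the Fontaine–Mazur conjecture (see [Pa]). Parity for residually irreducible newforms of even weight and trivial character is [Ne1, Theorem B].

Let $n\ge2$. By [BLGGT, Theorem 4.5.1 and Corollary 4.5.2], $\rho$ becomes automorphic over a totally real Galois extension $F'/\mathbb Q$ over which (b) still holds. By solvable descent, $\rho$ is good over $F'^{\,\Gamma}$ for every solvable subgroup $\Gamma\subset\operatorname{Gal}(F'/\mathbb Q)$.

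Brauer's theorem gives $1=\sum_\Gamma n_\Gamma\operatorname{Ind}_\Gamma1$ with each $\Gamma$ solvable. Tensor this identity with $V$. Both sides of $\mathrm P$ are multiplicative and invariant under induction, so Corollary 5.6 gives the result. ∎

We use the following case of [FKP, Theorem A].

> Let $p$ be large in terms of $n$. Let $\overline\rho:G_{\mathbb Q,S}\to\mathrm{GSp}_{2n}(k)$ have multiplier $\omega$ and satisfy (b). Suppose we are given local lifts with multiplier $\chi$ at all $v\in S$, the one at $p$ being crystalline with distinct weights. After a finite extension of $E$ depending only on these lifts, there are finitely ramified global lifts with multiplier $\chi$ that satisfy (c). At $p$ they can be taken arbitrarily close to the given lift, and on the same crystalline component.

Choose $C(r)$ so that this theorem applies, and $p\ge2(2n+1)$, whenever $2n\le r$ and $p>C(r)$.

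Replacing $V$ by $\operatorname{Ind}_K^{\mathbb Q}V$, we may assume $K=\mathbb Q$. The induced representation is FL at $p$, because $p$ is unramified in $K$.

Let $\overline Y$ be any symplectic representation of $G_{\mathbb Q}$ over $k$ that is FL at $p$. After enlarging $E$, it has symplectic local lifts everywhere. At $p$ this is Proposition 3.1. Away from $p$, lifts exist by flatness of the moduli of Langlands parameters [DHKM], and the multiplier can be adjusted by a twist because $p$ is odd.

Put $\mathfrak d(\overline Y)=\mathfrak d(\mathbf T)$ for any collection $\mathbf T$ of local lifts with $T_p$ FL. This is well defined by Proposition 2.1(2) and the opening of §3. It is multiplicative in orthogonal sums. We compute it in two cases.

**Case 1: $\overline Y$ is absolutely irreducible, of dimension at most $\dim V$.** We first check (b). If it failed, Clifford theory would give $\overline Y\cong\overline Y\otimes\omega^j$ with $0<j\le(p-1)/2$. Both sides have weights in $[1-h,h+j]$, an interval of length at most $p-2$. Their Fontaine–Laffaille weights would therefore agree. This is impossible, since the two multisets differ by a shift of $j$.

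Take $W\sim W'$ from Proposition 3.1. The theorem of [FKP] gives a global lift $Y$ satisfying (a), (b), (c). By Lemma 2.2(2), we may take it so close to $W'$ that $Y|_{G_{\mathbb Q_p}}\sim W'\sim W$. Propositions 6.1 and 2.1 now give $\mathfrak d(\overline Y)=1$.

**Case 2: $\overline Y=\overline X\oplus\overline X^*(1)$ is hyperbolic.** Choose local lifts $X_v$ of $\overline X$, with $X_p$ FL, and put $T_v=X_v\oplus X_v^*(1)$. Let $d^\pm$ be the dimensions of the eigenspaces of complex conjugation on $\overline X$. Let $a$ be the sum of the weights of $X_p$, and let $b$ be the number of positive ones.

The group $\operatorname{Sel}_{\mathbf T}$ is the direct sum of a Selmer group for $\overline X$ and its dual Selmer group. The local condition for $\overline X$ has dimension $h^0(\mathbb Q_v,\overline X)$ at finite $v\ne p$, and $h^0(\mathbb Q_p,\overline X)+b$ at $p$. The Greenberg–Wiles formula gives
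$$\dim\operatorname{Sel}_{\mathbf T}-h^0(\mathbb Q,\overline Y)\equiv b-d^+\pmod 2.$$
Counting weights gives
$$t(T_p)\equiv a+d^++d^--b\pmod 2.$$
Finally, $\varepsilon_v(T_v)=(\det X_v)(-1)$, and this sign can be read off modulo $\varpi$. The character $\det\overline X$ equals $\omega^a$ on inertia at $p$. So global reciprocity gives
$$\prod_{v\in S}\varepsilon_v(T_v)=(-1)^{a+d^-}.$$
The three exponents have even sum. Hence $\mathfrak d(\overline Y)=1$.

**Conclusion.** Enlarge $E$ so that all residual constituents of $V$ are absolutely irreducible. Choose a stable lattice $\Lambda$ with $\varpi\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$. After adjoining $\varpi^{1/2}$, the lattice $\Lambda+\varpi^{1/2}\Lambda^\vee$ is self-dual.

Let $\overline X$ be a maximal isotropic subrepresentation of its reduction. Choose a symplectic basis lifting one adapted to $\overline X\subset\overline X^\perp$. Adjoin a cube root $\eta$ of a uniformizer, and conjugate by the block diagonal matrix $\operatorname{diag}(\eta,1,\eta^{-1})$. The off-diagonal blocks remain integral and now reduce to zero. We obtain a symplectic lattice $T\subset V$ with
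$$\overline T=\big(\overline X\oplus\overline X^*(1)\big)\perp\overline X^\perp/\overline X.$$

The last summand has no nonzero isotropic subrepresentation, so it is an orthogonal sum of absolutely irreducible symplectic representations. All summands are FL at $p$. Cases 1 and 2 give $\mathfrak d(\overline T)=1$, and Proposition 2.1(1) gives $\mathrm P(V)$. ∎
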